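\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\bB{{\mathbf B}}
\newcommand\bC{{\mathbf C}}
\newcommand\bn{{\mathbf n}}
\newcommand\bmm{{\mathbf m}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cG{{\mathcal G}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\cT{{\mathcal T}}
\newcommand\cX{{\mathcal X}}
\newcommand\cY{{\mathcal Y}}
\newcommand\de{\partial}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
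\DeclareMathOperator{\tr}{tr}

\title[Nonuniqueness of tangent cones]{Nonuniqueness of tangent cones for $2$-dimensional stationary varifolds with density at least one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a stationary rectifiable $2$-varifold in $\R^3$ which has density at least $1$ at every point of its support and has a continuum of tangent cones at the origin. Hence, in the class of Allard's compactness and regularity theorems, uniqueness of tangent cones holds only in dimension one. The multiplicity of the example is real valued, but its tangent cones are sums of planes with integer multiplicities. The mass ratios converge at the rate $|\log r|^{-1}$, and any higher power of the logarithm would force uniqueness.
\end{abstract}

\maketitle

The subject of this paper is the blow-up behavior of stationary varifolds whose density is bounded away from zero. We use the notation of \cite{Sim}, and write $|\Sigma|$ for the varifold of multiplicity one induced by a surface $\Sigma$.

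\begin{definition}\label{d:class}
$\cS_m(\R^{m+n})$ is the class of stationary rectifiable $m$-varifolds $V$ in $\R^{m+n}$ such that $\Theta(V,x)\geq 1$ for every $x\in\spt\|V\|$. The multiplicity need not be an integer.
\end{definition}

Let $V_{x,r}$ be the image of $V$ under $y\mapsto (y-x)/r$. Allard proved that, for $V\in\cS_m$, every sequence $r_k\downarrow0$ has a subsequence along which $V_{x,r_k}$ converges to a cone of the same class, called a tangent cone (cf.~\cite[6.5]{All} and \cite[Section 42]{Sim}). Whether the cone can depend on the sequence is a question which goes back to that paper. We show that it can. For the statement, consider in $\R^3$ the coordinate planes $\Pi_i:=\{x_i=0\}$, the planes $P_t:=\{(s\cos t,x_2,s\sin t): s,x_2\in\R\}$ and the pairwise distinct cones
\[
\bC_t:=2|\Pi_1|+2|\Pi_2|+3|\Pi_3|+|P_t|+|P_{-t}|,\qquad t\in[0,\pi/2].
\]

\begin{theorem}\label{t:main}
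For every $\varepsilon>0$ there is $V\in\cS_2(\R^3)$ with the following properties.
\begin{itemize}
\item[(a)] The set of tangent cones to $V$ at $0$ is $\{\bC_t:t\in[0,\pi/2]\}$.
\item[(b)] $0\leq \dfrac{\|V\|(\bB_r)}{\pi r^2}-9\leq \dfrac{C}{|\log r|}$ for some constant $C$ and all $0<r<\frac12$.
\item[(c)] The multiplicity of $V$ is within $\varepsilon$ of an integer at $\|V\|$-a.e.\ point.
\end{itemize}
\end{theorem}

Allard and Almgren proved in \cite{AA1} that tangent cones are unique in $\cS_1$. The product of our example with $\R^{m-2}$ settles all the other dimensions.

\begin{corollary}\label{c:all}
For every $m\geq2$ and $n\geq1$ there is $V\in\cS_m(\R^{m+n})$ which has a continuum of tangent cones at each point of an $(m-2)$-dimensional subspace.
\end{corollary}

The power of the logarithm in (b) is optimal. This follows from a well-known consequence of the monotonicity formula, whose short proof we include.

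\begin{proposition}\label{p:rate}
Let $V\in\cS_m(\R^{m+n})$ and $\cE(r):=\frac{\|V\|(\bB_r)}{\omega_mr^m}-\Theta(V,0)$. If $\cE(r)\leq C|\log r|^{-\gamma}$ for some $\gamma>1$ and all small $r$, then $V$ has a unique tangent cone at $0$.
\end{proposition}

In dimension $m\geq2$ uniqueness is known under additional hypotheses. It holds if one tangent cone has multiplicity one and is smooth away from its vertex, by the theorem of Simon \cite{Si2}, which extends \cite{AA2}. In dimension $2$ it holds for soap films in $\R^3$ (Taylor \cite{Ta}), for area minimizing currents (White \cite{Wh}) and for almost minimizing currents (De Lellis, Spadaro and Spolaor \cite{DSS}).

Allard formulated his question under hypotheses weaker than those of Definition \ref{d:class}, and in that generality counterexamples are known. The one of Hutchinson and Meier \cite{HM} is not stationary and the one of Kiselman \cite{Ki} is not rectifiable. The closest result is due to Kol\'a\v r \cite{Ko}, who found stationary rectifiable $2$-varifolds in $\R^4$ with several tangents at a point. Their sheets branch infinitely often, with multiplicities tending to zero. To our knowledge the case of a positive lower density bound was open in every dimension $m\geq 2$. Other recent constructions of stationary varifolds, aimed at different phenomena, are in \cite{CM,DHLS}. We stress that our example is not integral, and we make no claim about integral varifolds or area minimizing currents.

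The construction can be compared with the uniqueness proofs of \cite{Wh,DSS}. There the cross section of the surface is split into Fourier modes. The mode of frequency one tilts the cone at no cost in area, while the others are controlled by a spectral gap. It is shown in \cite{DSS} that this control tolerates an error $r^{2+\alpha}$ in the minimality, and that the total tilt remains finite. Our example involves an error of the borderline size $\eta r^2$, namely the wetting energy of a minimal surface which meets a wall at an angle with cosine $\eta$. The modes with a gap stay of size $\eta$, but the tilt grows like $\eta\log(1/r)$. The surface therefore makes half a turn while the mass ratio changes only by $O(\eta)$. The reaction of the wall is supplied by a small jump in its multiplicity.

The main difficulty is that $\eta$ is constant along a contact line, whereas it must tend to $0$ at the origin. For this reason we let the rotating surface peel off the plane $\Pi_3$ and return to it after half a turn. The forces along the two curves where this happens are balanced by two thin minimal graphs, which we call lenses. This gives a self-contained block, and $V$ is obtained by adding infinitely many such blocks to the coordinate planes.

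Three ingredients are borrowed. Treating a contact angle by giving a multiplicity to the wetted region is a standard device, cf.~\cite{KT}. The one-phase free boundary problem appears as the small angle limit of capillary surfaces in \cite{CEL}. Finally, we solve that problem with the hodograph method of Helmholtz and Kirchhoff, cf.~\cite{BZ}.

\section{Proof of Proposition \ref{p:rate}}

We adapt Step 2 of the proof of \cite[Theorem 3.1]{DSS}. Fix $f\in C^1_c(\{a<|x|<1\})$, with $a>0$, and set $F(t):=r^{-m}\int f(x/r)\,d\|V\|$, where $r=e^{-t}$. Testing stationarity with $f(x/r)\,x$ we get
\[
F'(t)=r^{-m-1}\int\nabla f(x/r)\cdot x^\perp\,d\|V\|,\qquad\text{hence}\qquad
|F'(t)|^2\leq C\int_{\bB_r\setminus\bB_{ar}}\frac{|x^\perp|^2}{|x|^{m+2}}\,d\|V\|
\]
for $t\geq0$. By Fubini's theorem and the monotonicity formula, $\int_T^\infty|F'|^2\leq C\cE(e^{-T})\leq CT^{-\gamma}$ for large $T$. Thus $\int_T^{2T}|F'|\leq CT^{(1-\gamma)/2}$. Summing over $T=2^j$ we see that $F$ has a limit as $t\to\infty$. So all tangent cones have the same weight measure, and since they are rectifiable they coincide.\qed

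\section{Two technical lemmas}

We identify $\Pi_3$ with $\mathbb C$ through $\zeta=x_1+ix_2$ and let $Q:=\{x_1>0,\,x_2>0\}\subset\Pi_3$. The outer unit normal of a planar domain is denoted by $\bn$. A \emph{minimal piece} is the image of the closure of a bounded Lipschitz planar domain under an injective immersion of class $W^{2,p}$, $p>2$, with zero mean curvature. Its outer unit conormal is denoted by $\nu$. A \emph{signed varifold} is a difference of two varifolds.

Let $G$ be the group of the eight diagonal matrices with entries $\pm1$. A vector field $X$ is \emph{equivariant} if $X\circ O=OX$ for all $O\in G$. Such a field is tangent to each coordinate plane, and hence to each coordinate axis. The first lemma says that only these fields need to be balanced.

\begin{lemma}\label{l:reflection}
Let $\Sigma_1,\dots,\Sigma_l$ be minimal pieces and let $w_i:\Pi_i\to\R$ be bounded Borel functions with compact support. Assume that
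\begin{equation}\label{e:balance}
\sum_j\int_{\de\Sigma_j}X\cdot\nu=\sum_{i=1}^3\int_{\Pi_i}w_i\,\dv_{\Pi_i}X
\end{equation}
for every equivariant $X\in C^1_c(\R^3,\R^3)$. Then, for any constants $c_i$, the signed varifold
\[
\sum_{O\in G}\sum_j|O(\Sigma_j)|+\sum_{i=1}^3\Big(c_i-\sum_{O\in G}w_i\circ O\Big)|\Pi_i|
\]
has zero first variation.
\end{lemma}

\begin{proof}
Let $T:=\sum_j|\Sigma_j|-\sum_iw_i|\Pi_i|$. By \eqref{e:balance} and the divergence theorem, $\delta T$ vanishes on equivariant fields. For an arbitrary $X$ the field $\sum_OO^{-1}X\circ O$ is equivariant, and therefore $\sum_O\delta(O_\sharp T)(X)=\delta T(\sum_OO^{-1}X\circ O)=0$. The terms $c_i|\Pi_i|$ are stationary.
\end{proof}

The second lemma concerns a linear problem on long domains with corners.

\begin{definition}\label{d:quad}
Let $\Gamma_-$ and $\Gamma_+$ be disjoint embedded $C^2$ arcs, each joining the positive $x_1$-axis to the positive $x_2$-axis inside $Q$. Let $E_-\subset E_+$ be the bounded regions which they cut from $Q$. We call $\Omega:=E_+\setminus\overline{E_-}$ an \emph{acute quadrilateral} if its four interior angles belong to $]0,\pi/2[$. The two sides on the axes are its \emph{straight sides}.
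\end{definition}

Given such an $\Omega$, with largest angle $\bar\beta$, we fix $p$ and $K$ so that
\begin{equation}\label{e:p}
p>2,\qquad 2-\frac2p<\frac{\pi}{2\bar\beta},\qquad \overline\Omega\subset\{K^{-1}<|\zeta|<K\}.
\end{equation}
We will use the following classical fact, for $\Omega$ and for other acute quadrilaterals with the same angles.
\begin{itemize}
\item[(R)] Let $w\in W^{1,2}$ be a weak solution of $\Delta w=f\in L^p$ which satisfies on each side either $w=0$ or $\de_\bn w=\ell\in W^{1-1/p,p}$. Then $w\in W^{2,p}$. Moreover, for open sets $U'\subset\subset U\subset\R^2$, the $W^{2,p}$ norm of $w$ in $U'$ is bounded by a constant times the sum of the norms of $f$ and $\ell$ and the $L^2$ norm of $w$ in $U$. Here all sets are intersected with the domain, and the constant depends only on $p$, $U'$, $U$ and the part of the domain in $U$.
\end{itemize}
See \cite[Chapters 4 and 5]{Gr}. At a corner of angle $\beta$ the singular exponents are positive integer multiples of $\pi/(2\beta)$, so by \eqref{e:p} they all exceed $2-2/p$. No compatibility condition arises at an acute corner, and curved sides are straightened by a $C^2$ diffeomorphism whose differential at the corner is the identity. Recall also that $W^{1,p}$ is a Banach algebra and that $W^{2,p}\subset C^1$.

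For an integer $N\geq4$ set
\[
r_j:=K^{-4j},\qquad\lambda:=r_N,\qquad A:=E_+\setminus\lambda\overline{E_-},\qquad A_j:=A\cap\{K^{-3}r_j<|\zeta|<K^3r_j\},
\]
where $0\leq j\leq N$. The sets $A_j$ cover $A$, and the rescaled sets $r_j^{-1}A_j$ take only three shapes, which are Lipschitz and independent of $N$. We fix a smooth radial partition of unity $\chi_0,\dots,\chi_N$ on $\overline A$, subordinate to the above annuli and with scale invariant bounds. Let $I$ be the side of $A$ on the $x_1$-axis. Writing $f^{(j)}(\zeta):=f(r_j\zeta)$, we define
\begin{gather*}
\|v\|_\cX:=\max_j\,r_j^{-1}\|v^{(j)}\|_{W^{2,p}},\qquad
[B]:=\max_j\big(\|B^{(j)}\|_{W^{1,p}}+\|B^{(j)}/x_1\|_{L^p}\big),\\
\|(f,\ell)\|_\cY:=\sum_j\big(r_j\|f^{(j)}\|_{L^p}+\|\ell^{(j)}\|_{W^{1-1/p,p}}\big).
\end{gather*}
The norms on the right are taken on $r_j^{-1}A_j$ or, for $\ell$, on its side on the $x_1$-axis. We also set
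\[
\cD v:=x_1\nabla\Big(\frac v{x_1}\Big)=\nabla v-\frac{v}{x_1}\,e_1.
\]
The function $x_1$ is the tilting mode, and $\cD$ annihilates it.

\begin{lemma}\label{l:linear}
There is a constant $C$, independent of $N$, with the following properties.
\begin{itemize}
\item[(i)] If $v\in W^{2,p}(A)$ vanishes on the $x_2$-axis, then $\sup|v/x_1|+[\cD v]\leq C\|v\|_\cX$.
\item[(ii)] If $\|(f,\ell)\|_\cY<\infty$, the problem
\[
\Delta w=f\ \text{ in }A,\qquad\de_\bn w=\ell\ \text{ on }I,\qquad w=0\ \text{ on }\de A\setminus I
\]
has a unique solution $w=:\cT(f,\ell)$ in $W^{2,p}(A)$, and $\|w\|_\cX\leq C\|(f,\ell)\|_\cY$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The two corners on the $x_2$-axis are acute. Hence there is $c>0$, independent of $N$, such that the horizontal segment from $\zeta\in A$ to the $x_2$-axis lies in $\overline A$ whenever $x_1<c|\zeta|$. At such points
\[
\frac{v(\zeta)}{x_1}=\int_0^1\de_1v(sx_1,x_2)\,ds .
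\]
Since $\int_0^1s^{-1/p}ds<\infty$, Minkowski's inequality bounds the rescaled $W^{1,p}$ norms of $v/x_1$ in this region by $C\|v\|_\cX$. Where $x_1\geq c|\zeta|$ the same bound is obvious. The two expressions for $\cD v$ now give (i).

(ii) A unique weak solution exists by the Lax--Milgram theorem. Because $\|\cdot\|_\cY$ is a sum over $j$, the partition of unity reduces the estimate to data of norm at most $1$ supported in a single $\overline{A_j}$. We rescale so that $r_j=1$. As $w$ vanishes on the $x_2$-axis, the Poincar\'e inequality bounds its $W^{1,2}$ norm on $A_j$ and on the adjacent pieces by $C\|\nabla w\|_{L^2(A)}$. Testing the equation with $w$ we obtain $\|\nabla w\|_{L^2(A)}\leq C$. Then (R) bounds the $C^1$ norm of $w$ on $A_j$, and so $|w|\leq Mx_1$ on $A_j$, with $M$ independent of $j$ and $N$.

The function $h:=(w-Mx_1)_+$ vanishes on $A_j$ and on $\de A\setminus I$. Therefore $\int\nabla w\cdot\nabla h=0$ and $\int\nabla x_1\cdot\nabla h=\int_Ih\,e_1\cdot\bn=0$, which gives $h=0$. The same applies to $-w$, so $|w|\leq Mx_1$ on all of $A$. Applying (R) to each rescaled piece we conclude that $\|w\|_\cX\leq C$.
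\end{proof}

\section{A rotating minimal surface and the proof of Theorem \ref{t:main}}

The block described in the introduction is given by the next theorem.

\begin{theorem}[Half a turn at small cost]\label{t:block}
There are constants $K>1$, $C$ and $N_0$ with the following property. Let $N\geq N_0$ be an integer and set
\begin{equation}\label{e:eta}
\lambda:=K^{-4N},\qquad\eta:=\frac{\pi^2}{2\log(1/\lambda)}=\frac{\pi^2}{8N\log K}.
\end{equation}
Then there are minimal pieces $L_1,L_2,S\subset\{\lambda/K\leq|x|\leq2K\}$ and bounded Borel functions $\theta_i:\Pi_i\to\R$ such that the signed varifold
\[
T^N:=\sum_{O\in G}\big(|O(L_1)|+|O(L_2)|+|O(S)|\big)+\sum_{i=1}^3\theta_i|\Pi_i|
\]
satisfies:
\begin{itemize}
\item[(i)] $\delta T^N=0$, and the total variation of $T^N$ in $\bB_{2K}$ is at most $C$;
\item[(ii)] each $\theta_i$ vanishes in $\bB_{\lambda/K}$ and equals a constant in $[0,C\eta]$ outside $\bB_{2K}$;
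\item[(iii)] $|\theta_1|\leq C\sqrt\eta$, $|\theta_2|\leq C\sqrt\eta$, $\theta_3\geq-4$ and $\dist(\theta_3,\mathbb Z)\leq C\eta$;
\item[(iv)] if $N\to\infty$ along a sequence and the radii $\rho=\rho(N)$ satisfy $\min\{\pi,\frac{2\eta}\pi\log^+\frac1\rho\}\to t$, then
\[
(T^N)_{0,\rho}\to|P_t|+|P_{-t}|-2|\Pi_3|\qquad\text{in }\R^3\setminus\{0\}.
\]
\end{itemize}
\end{theorem}

Note that the limit in (iv) is zero when $t=0$ or $t=\pi$.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $N_k:=2^kN_0$ and let $\lambda_k$ and $\eta_k=2^{-k}\eta_0$ be given by \eqref{e:eta}. Set $s_0:=1$ and $s_{k+1}:=s_k\lambda_k/(4K^2)$. Let $T_k$ be the image of $T^{N_k}$ under $x\mapsto s_kx$ and define
\[
V:=2|\Pi_1|+2|\Pi_2|+5|\Pi_3|+\sum_{k\geq0}T_k .
\]
The total variation of $T_k$ in $\bB_R$ is at most $C(s_k^2+\eta_kR^2)$. So the series converges and $\delta V=0$.

The negative part of $T_k$ lies on the coordinate planes and in the shell $\{4Ks_{k+1}\leq|x|\leq2Ks_k\}$. These shells are pairwise disjoint. By (iii), if $N_0$ is large, $V$ is therefore the sum of countably many minimal pieces with multiplicity one and of the three coordinate planes with multiplicities at least $1$. The latter are within $C\sqrt{\eta_0}$ of an integer, which gives (c). The density of a stationary varifold is upper semicontinuous, so $V\in\cS_2(\R^3)$.

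Let $\rho_k:=3Ks_k$. By (ii), near $\de\bB_{\rho_k}$ the varifold $V$ consists of the coordinate planes with constant multiplicities, whose sum $m_k$ lies in $[9,9+C\eta_k]$. Testing stationarity with radial fields gives $\|V\|(\bB_{\rho_k})=m_k\pi\rho_k^2$. By monotonicity $\Theta(V,0)=9$, and for $\rho_{k+1}<r\leq\rho_k$ the mass ratio is at most $9+C\eta_k$. For such $r$ we also have $\log(1/r)\leq C\sum_{j\leq k}N_j\leq C/\eta_k$. This proves (b).

Consider now a sequence $r\downarrow0$ and define $k=k(r)$ by $\rho_{k+1}<r\leq\rho_k$. We examine $(T_j)_{0,r}$ on a fixed compact subset of $\R^3\setminus\{0\}$. By (ii), the terms with $j\leq k-2$ eventually vanish there, and those with $j\geq k+2$ have total mass $O(\eta_k)$. The terms $j=k-1$ and $j=k+1$ tend to $0$ by (iv), with $t=\pi$ and $t=0$ respectively. Along a subsequence (iv) applies to the term $j=k$, with some $t\in[0,\pi]$. By (b) no mass concentrates at the origin, and so $V_{0,r}\to\bC_{\min\{t,\pi-t\}}$ along this subsequence. Conversely, for $t\in[0,\pi/2]$ the radii $r=s_k\lambda_k^{t/\pi}$ produce $\bC_t$. This proves (a).
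\end{proof}

\subsection{The lenses} The model for $L_1$ and $L_2$ is a nondegenerate solution of a one-phase free boundary problem. We postpone its construction to the last section.

\begin{lemma}\label{l:model}
There are an acute quadrilateral $\Omega$, constants $0<a_+<a_-$ and a harmonic function $u$ on $\Omega$, of class $W^{3,p}(\Omega)$ for every $p$ as in \eqref{e:p}, with the following properties.
\begin{itemize}
\item[(i)] $\de_\bn u=1$ on the straight sides, while $u=0$ and $|\nabla u|=a_\pm$ on $\Gamma_\pm$.
\item[(ii)] $\zeta\cdot\nabla u\neq0$ on the closed arcs $\Gamma_\pm$.
\item[(iii)] On $\Gamma_\pm$ set $\omega:=\nabla u/a_\pm$ and $\kappa:=-\nabla^2u(\omega,\omega)/a_\pm$. The solutions $\varphi\in W^{2,p}(\Omega)$ of
\begin{equation}\label{e:jacobi}
\Delta\varphi=0,\qquad\de_\bn\varphi=0\ \text{ on the straight sides},\qquad\de_\omega\varphi+\kappa\varphi=0\ \text{ on }\Gamma_\pm
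\end{equation}
are exactly the multiples of $\varphi_0:=\zeta\cdot\nabla u-u$.
\end{itemize}
\end{lemma}

From now on $\Omega$ is this quadrilateral, $p$ and $K$ are as in \eqref{e:p}, and $\lambda$ and $\eta$ are as in \eqref{e:eta}. Constants are independent of $N$. We call \emph{displacement} a function $\psi\in W^{2,p}(\R^2)$ with compact support in $\{K^{-1}<|\zeta|<K\}$. If its norm $\|\psi\|$ is small, then $\Psi(\zeta):=(1+\psi(\zeta))\zeta$ is a $C^1$ diffeomorphism which preserves this annulus and every ray from the origin.

The next proposition shows that a lens can absorb any small force $\sigma$ along its curved sides.

\begin{proposition}\label{p:lens}
There is $\delta>0$ such that, if $\eta<\delta$ and $\sigma\in W^{1-1/p,p}(\Gamma_+\cup\Gamma_-)$ has norm $\|\sigma\|<\delta$, then there are $\mu\in\R$, a displacement $\psi$ and $h\in W^{2,p}(\Psi(\Omega))$ with the following properties. The graph of $h$ is minimal, $h=0$ on $\Psi(\Gamma_\pm)$ and, with $W:=\sqrt{1+|\nabla h|^2}$,
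\begin{align}
W^{-1}\de_\bn h&=\sqrt\eta&&\text{on the straight sides},\label{e:lens1}\\
W^{-1}\circ\Psi&=1-\tfrac\eta2(a_+^2+\mu-\sigma)&&\text{on }\Gamma_+,\label{e:lens2}\\
W^{-1}\circ\Psi&=1-\tfrac\eta2(a_-^2-\sigma)&&\text{on }\Gamma_-.\label{e:lens3}
\end{align}
Moreover $\|h\|_{C^1}\leq C\sqrt\eta$, $|\mu|+\|\psi\|\leq C(\eta+\|\sigma\|)$, and $\sigma\mapsto\psi$ is $C$-Lipschitz.
\end{proposition}

\begin{proof}
Fix a smooth function $\chi$ on $\overline\Omega$ which equals $1$ near $\Gamma_\pm$ and is supported where $\zeta\cdot\nabla u\neq0$. Given a small $\varphi\in W^{2,p}(\Omega)$, set
\[
\psi:=-\frac{\chi\varphi}{\zeta\cdot\nabla u},\qquad U\circ\Psi:=u+(1-\chi)\varphi,\qquad h:=\sqrt\eta\,U .
\]
Since $u\in W^{3,p}$ we have $\psi\in W^{2,p}(\Omega)$, and we extend it to a displacement by a fixed bounded linear operator. Clearly $h=0$ on $\Psi(\Gamma_\pm)$. We have $W^2=1+\eta|\nabla U|^2$ and $1-W^{-1}=\eta|\nabla U|^2/(W(W+1))$. The remaining conditions therefore amount to the vanishing of
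\[
\mathcal F(\varphi,\mu,\eta,\sigma):=\Big(\dv\frac{\nabla U}W\circ\Psi,\quad\frac{\de_\bn U}W\circ\Psi-1,\quad\frac{2|\nabla U|^2}{W(W+1)}\circ\Psi-a_\pm^2-\mu\mathbf 1_{\Gamma_+}+\sigma\Big).
\]
The first component lies in $L^p(\Omega)$. The other two lie in $W^{1-1/p,p}$ of the straight and of the curved sides respectively. As $\nabla U\circ\Psi=(\nabla\Psi)^{-T}\nabla(U\circ\Psi)$ and $W^{1,p}$ is an algebra, $\mathcal F$ is smooth in a neighborhood of $0$, where $\eta$ is regarded as a free real parameter. Lemma \ref{l:model}(i) gives $\mathcal F(0)=0$.

The derivative of $\nabla U\circ\Psi$ at $0$ in the direction $\varphi$ is
\[
\nabla((1-\chi)\varphi)-\nabla(\psi\,\zeta\cdot\nabla u)+\psi\,\nabla^2u\,\zeta=\nabla\varphi+\psi\,\nabla^2u\,\zeta ,
\]
and that of $\Delta U\circ\Psi$ is $\Delta\varphi+\psi\,\zeta\cdot\nabla\Delta u=\Delta\varphi$. On the straight sides $\nabla^2u(\bn,\zeta)=0$, because $\de_\bn u$ is constant there. On $\Gamma_\pm$ we have $\nabla^2u\,\omega=-a_\pm\kappa\,\omega$, because $|\nabla u|$ is constant there. Hence the differential of $\mathcal F$ in $(\varphi,\mu)$ at $0$ is
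\begin{equation}\label{e:diff}
(\varphi,\mu)\mapsto\mathcal L\varphi-\mu\,(0,0,\mathbf 1_{\Gamma_+}),\qquad\mathcal L\varphi:=\big(\Delta\varphi,\ \de_\bn\varphi,\ 2a_\pm(\de_\omega\varphi+\kappa\varphi)\big).
\end{equation}
On each arc $\omega$ equals $\bn$ or $-\bn$. So, up to nonzero constant factors, $\mathcal L$ is a compact perturbation of the Neumann problem, and by (R) it is Fredholm of index $0$. By Lemma \ref{l:model}(iii) its kernel is $\R\varphi_0$, and thus its range has codimension one. If $(0,0,\mathbf 1_{\Gamma_+})$ were in the range, Green's formula would give $\int_{\Gamma_+}\varphi_0=0$. This is impossible, since $\varphi_0=\zeta\cdot\nabla u$ does not vanish on $\Gamma_+$. Therefore \eqref{e:diff} is an isomorphism once $\varphi$ is restricted to a closed complement of $\R\varphi_0$. The implicit function theorem yields $(\varphi,\mu)$ as a smooth function of $(\eta,\sigma)$ which vanishes at $0$, and all the claims follow.
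\end{proof}

\subsection{The rotating surface} We look for $S$ as the image of a map
\begin{equation}\label{e:param}
\zeta\mapsto\big(x_1\cos\vartheta(\zeta),\ x_2,\ x_1\sin\vartheta(\zeta)\big).
\end{equation}
Set $B:=x_1\nabla\vartheta$, $W_S:=\sqrt{1+|B|^2}$, $e_\rho:=(\cos\vartheta,0,\sin\vartheta)$ and $e_\vartheta:=(-\sin\vartheta,0,\cos\vartheta)$. The partial derivatives of \eqref{e:param} are $e_\rho+B_1e_\vartheta$ and $e_2+B_2e_\vartheta$, and the area element is $W_S$. Hence, if $\vartheta,B\in W^{1,p}$ and $\dv(x_1B/W_S)=0$, the image is a minimal piece.

\begin{proposition}\label{p:rotor}
There is $\delta>0$ with the following property for all large $N$. Let $\psi_1,\psi_2$ be displacements of norm at most $\delta$, and set $\psi(\zeta):=\psi_1(\zeta)+\psi_2(\zeta/\lambda)$ and $\Psi(\zeta):=(1+\psi(\zeta))\zeta$. Then there is $\vartheta\in W^{1,p}(\Psi(A))$ such that
\begin{gather}
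\dv\frac{x_1B}{W_S}=0\ \text{ in }\Psi(A),\qquad\frac{B\cdot\bn}{W_S}=\eta\ \text{ on }\Psi(I),\label{e:rot1}\\
\vartheta=0\ \text{ on }\Psi(\Gamma_+),\qquad\vartheta=\pi\ \text{ on }\Psi(\lambda\Gamma_-),\label{e:rot2}\\
[B\circ\Psi]+\sup\Big|\vartheta-\frac{2\eta}\pi\log\frac1{|\zeta|}\Big|\leq C\eta .\label{e:rot3}
\end{gather}
The map $(\psi_1,\psi_2)\mapsto B\circ\Psi$ is $C\eta$-Lipschitz with respect to the norm $[\,\cdot\,]$.
\end{proposition}

\begin{proof}
We take as unknown the function $v:=x_1\,(\vartheta\circ\Psi)$ on $A$, which is required to vanish on the $x_2$-axis. Then $B\circ\Psi=M\cD v$, where $M:=(1+\psi)(\nabla\Psi)^{-T}$. With $Y:=(1+|M\cD v|^2)^{-1/2}M\cD v$, the equations \eqref{e:rot1} read
\begin{equation}\label{e:pullback}
\Big(\tr\big(\nabla Y\,(\nabla\Psi)^{-1}\big)+\frac{Y_1}{(1+\psi)x_1},\ \ Y\cdot\bn\Big)=(0,\eta).
\end{equation}
Observe that $\dv\cD v+(\cD v)_1/x_1=\Delta v$ and that $\cD v\cdot\bn=\de_\bn v$ on $I$. Accordingly we write the left hand side of \eqref{e:pullback} as $(\Delta v,\de_\bn v)+\cR(v,\psi)$.

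On each rescaled piece, the fields $Z\in W^{1,p}$ with $Z/x_1\in L^p$ form a Banach module over $W^{1,p}$. Hence the rescaled remainder is a smooth function of $(\cD v)^{(j)}$ in this space and of $\psi^{(j)}\in W^{2,p}$, near the origin and uniformly in $j$. It vanishes when $(\cD v)^{(j)}=0$. When $\psi^{(j)}=0$ it is of third order in $(\cD v)^{(j)}$, and this is the case for all $j\neq0,N$. Summing over $j$ we find that, if $[\cD v],[\cD v']\leq s$ and $s$ and $\delta$ are small,
\begin{equation}\label{e:remainder}
\|\cR(v,\psi)-\cR(v',\psi')\|_\cY\leq C(\delta+Ns^2)[\cD v-\cD v']+Cs\sum_{i=1}^2\|\psi_i-\psi_i'\|.
\end{equation}
Moreover $\cR(0,\psi)=0$.

Next consider the harmonic function
\[
v_0:=-\frac{2\eta}\pi\re\Big(\zeta\log\frac\zeta i\Big)=\frac{2\eta}\pi\,x_1\Big(\log\frac1{|\zeta|}-b\cot b\Big),\qquad b:=\frac\pi2-\arg\zeta\in\Big[0,\frac\pi2\Big].
\]
It vanishes on the $x_2$-axis and satisfies $\de_\bn v_0=\eta$ on $I$ and $[\cD v_0]\leq C\eta$. Set
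\[
v_*:=v_0-\chi_0v_0+\chi_N(\pi x_1-v_0).
\]
Then $v_*=0$ on $\Gamma_+$ and $v_*=\pi x_1$ on $\lambda\Gamma_-$. By \eqref{e:eta} we have $\frac{2\eta}\pi\log\frac1\lambda=\pi$, and hence $\|v_*-v_0\|_\cX\leq C\eta$. This difference vanishes outside $A_0\cup A_N$. So Lemma \ref{l:linear} gives
\[
[\cD v_*]\leq C\eta,\qquad\|w_*\|_\cX\leq C_1\eta,\qquad\text{where }w_*:=\cT(-\Delta v_*,\,\eta-\de_\bn v_*).
\]

The function $v=v_*+w$ solves \eqref{e:pullback} and \eqref{e:rot2} provided that
\begin{equation}\label{e:fixed}
w=w_*-\cT\cR(v_*+w,\psi).
\end{equation}
Consider the set of those $w$ which vanish on $\de A\setminus I$ and satisfy $\|w\|_\cX\leq2C_1\eta$. On this set \eqref{e:remainder} applies with $s=C\eta$, and $Ns^2\leq C\eta$ by \eqref{e:eta}. If $\delta$ is small and $N$ is large, the right hand side of \eqref{e:fixed} thus maps the set into itself with Lipschitz constant at most $\frac12$. By \eqref{e:remainder} its fixed point is a $C\eta$-Lipschitz function of $(\psi_1,\psi_2)$. Since $\|v-v_0\|_\cX\leq C\eta$, the remaining claims follow from Lemma \ref{l:linear}(i).
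\end{proof}

\subsection{Proof of Theorem \ref{t:block}} We assume throughout that $N$ is large.

\medskip

\textsc{Step 1. Coupling.} Let $\sigma\in W^{1-1/p,p}(\Gamma_+\cup\Gamma_-)$ satisfy $\|\sigma\|\leq\sqrt\eta$. We apply Proposition \ref{p:lens} to $\sigma\mathbf 1_{\Gamma_+}$ and to $\sigma\mathbf 1_{\Gamma_-}$, and obtain respectively $(\mu_1,\psi_1,h_1)$ and $(\mu_2,\psi_2,h_2)$. Then we apply Proposition \ref{p:rotor} to $(\psi_1,\psi_2)$ and define
\[
\tilde\sigma(\zeta):=\begin{cases}\frac2\eta\big(1-W_S^{-1}(\Psi(\zeta))\big)&\text{for }\zeta\in\Gamma_+,\\[2pt]
\frac2\eta\big(1-W_S^{-1}(\Psi(\lambda\zeta))\big)&\text{for }\zeta\in\Gamma_-.\end{cases}
\]
Recall that $1-W_S^{-1}=|B|^2/(W_S(W_S+1))$. The trace theorem and the estimates of the two propositions then show that $\|\tilde\sigma\|\leq C\eta$ and that $\sigma\mapsto\tilde\sigma$ is $C\eta$-Lipschitz. We let $\sigma$ be the fixed point of this map. In particular $|\mu_1|+|\mu_2|\leq C\eta$.

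Consider the nested regions
\[
E_1^+:=\Psi(E_+)\ \supset\ E_1^-:=\Psi(E_-)\ \supset\ E_2^+:=\Psi(\lambda E_+)\ \supset\ E_2^-:=\Psi(\lambda E_-),
\]
and set $\Omega_i:=E_i^+\setminus\overline{E_i^-}$ and $A':=\Psi(A)=E_1^+\setminus\overline{E_2^-}$. Let $L_1$ be the graph of $h_1$ over $\overline{\Omega_1}$, let $L_2$ be the graph of $\lambda h_2(\cdot/\lambda)$ over $\overline{\Omega_2}$, and let $S$ be the image of $\overline{A'}$ under \eqref{e:param}. These minimal pieces lie in $\{\lambda/K\leq|x|\leq2K\}$ and have area at most $C$.

In the next two steps we verify \eqref{e:balance} for an equivariant field $X$. The side of $S$ on the $x_2$-axis gives no contribution, because $X$ is tangent to it.

\medskip

\textsc{Step 2. The sides in $\Pi_3$.} Along a curved side of a lens, with graph function $h$, the conormal is $(\bn+\de_\bn h\,e_3)/W$. Hence $X\cdot\nu=W^{-1}X\cdot\bn$. Similarly $X\cdot\nu=W_S^{-1}X\cdot\bn$ along the outer curved side of $S$, where $\vartheta=0$. For the inner curved side, where $\vartheta=\pi$, we get the same formula after applying $\mathrm{diag}(-1,1,-1)\in G$, which does not change the integral of $X\cdot\nu$.

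By \eqref{e:lens2}, \eqref{e:lens3} and the identity $\sigma=\tilde\sigma$, the total coefficient of $X\cdot\bn$ on the curved side of $E_i^\pm$ is a constant $c_i^\pm$, namely
\begin{align*}
c_1^+&=2-\tfrac\eta2(a_+^2+\mu_1),&c_1^-&=1-\tfrac\eta2a_-^2,\\
c_2^+&=1-\tfrac\eta2(a_+^2+\mu_2),&c_2^-&=2-\tfrac\eta2a_-^2 .
\end{align*}
Here $\bn$ points out of $E_i^+$ and into $E_i^-$. Since $X$ is tangent to the axes, the divergence theorem shows that these sides contribute $\int_{\Pi_3}w_3\dv_{\Pi_3}X$, where
\[
w_3:=c_1^+\mathbf 1_{E_1^+}-c_1^-\mathbf 1_{E_1^-}+c_2^+\mathbf 1_{E_2^+}-c_2^-\mathbf 1_{E_2^-}.
\]
On $E_2^-$ this function equals
\[
c_0:=\eta\big(a_-^2-a_+^2-\tfrac12(\mu_1+\mu_2)\big)\in\,]0,C\eta].
\]
Its other values are $0$, $c_1^+$, $c_1^+-c_1^-$ and $c_0+c_2^-$. Therefore, almost everywhere,
\begin{equation}\label{e:w3}
w_3\leq2+c_0\qquad\text{and}\qquad|w_3-\mathbf 1_{\Omega_1}-\mathbf 1_{\Omega_2}-\mathbf 1_{A'}|\leq C\eta .
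\end{equation}

\medskip

\textsc{Step 3. The sides in $\Pi_1$ and $\Pi_2$.} Each remaining side lies in one of these planes, which the piece meets transversally. The outer normal $\bn$ of the parameter domain is normal to that plane, and $\nu\cdot\bn>0$. Let $\mathbf N$ be a unit normal to the piece, and let $\bmm$ be the normalized projection of $\mathbf N$ onto the plane. Then $(\bmm,\bn)$ and $(\mathbf N,\nu)$ are orthonormal bases of the normal space of the side, with $\mathbf N\cdot\bmm>0$ and $\nu\cdot\bn>0$. It follows that $\nu\cdot\bmm=-\mathbf N\cdot\bn$, and so
\[
X\cdot\nu=-(\mathbf N\cdot\bn)\,X\cdot\bmm .
\]

For a lens we take $\mathbf N=(e_3-\nabla h)/W$. By \eqref{e:lens1}, $X\cdot\nu=\sqrt\eta\,X\cdot\bmm$, with $\bmm$ pointing upwards. The side is a graph over a segment of a coordinate axis, and its endpoints are on the axis. Let $w$ equal $\mathrm{sign}(x_3)$ in the planar region between the side and the segment, and $0$ elsewhere. Since $X$ is tangent to the axis, the side contributes $\sqrt\eta\int_{\Pi_i}w\dv_{\Pi_i}X$.

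For $S$ we take $\mathbf N=(e_\vartheta-B_1e_\rho-B_2e_2)/W_S$. By \eqref{e:rot1}, $X\cdot\nu=\eta\,X\cdot\bmm$. In the polar coordinates $(x_1,x_3)=\rho(\cos t,\sin t)$ of $\Pi_2$, with $-\frac\pi2<t<\frac{3\pi}2$, the side is the curve $t=\vartheta(\rho,0)$, and $\bmm$ points towards increasing $t$. We extend $\vartheta(\rho,0)$ continuously, by $\pi$ for smaller $\rho$ and by $0$ for larger $\rho$, and set
\[
w_S:=\mathbf 1_{\{0<t<\vartheta(\rho,0)\}}-\mathbf 1_{\{\vartheta(\rho,0)<t<0\}}.
\]
Apart from the side, $w_S$ jumps only along the $x_1$-axis, to which $X$ is tangent. So this side contributes $\eta\int_{\Pi_2}w_S\dv_{\Pi_2}X$.

Adding these terms we obtain \eqref{e:balance}, with functions $w_1,w_2$ which are supported in $\bB_{2K}$ and bounded by $C\sqrt\eta$. In $\bB_{\lambda/K}$ we have $w_1=0$ and $w_2=\eta\mathbf 1_{\{x_3>0\}}$. Define
\[
\theta_1:=-\sum_{O\in G}w_1\circ O,\qquad\theta_2:=4\eta-\sum_{O\in G}w_2\circ O,\qquad\theta_3:=2c_0-\sum_{O\in G}w_3\circ O .
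\]
Then (i) follows from Lemma \ref{l:reflection}. Since $\theta_3(x_1,x_2)=2c_0-2w_3(|x_1|,|x_2|)$, (ii) and (iii) follow from \eqref{e:w3}, after a modification on a null set.

\medskip

\textsc{Step 4. Proof of (iv).} We rescale by $\rho$ and work on a fixed shell $\{R^{-1}\leq|x|\leq R\}$. The terms $\theta_1|\Pi_1|$ and $\theta_2|\Pi_2|$ tend to $0$. By \eqref{e:w3} we may replace $\theta_3|\Pi_3|$ with $-\sum_O(|O(\Omega_1)|+|O(\Omega_2)|+|O(A')|)$. The graph functions of the lenses satisfy the scale invariant bound $|h|/|\zeta|+|\nabla h|\leq C\sqrt\eta$, so $|L_i|-|\Omega_i|$ tends to $0$.

Let $O_t$ be the rotation about the $x_2$-axis which maps $e_1$ to $(\cos t,0,\sin t)$. By \eqref{e:rot3}, $|\vartheta-t|+|B|\to0$ uniformly on the part of $A'$ which corresponds to the shell. Hence $|S|-|O_t(A')|$ tends to $0$, and we are left with the rescalings of
\[
\sum_{O\in G}\big(|OO_t(A')|-|O(A')|\big).
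\]
If $t\in\{0,\pi\}$, then $O_t\in G$ and the sum is zero. If $0<t<\pi$, then $\rho\to0$ and $\rho/\lambda\to\infty$, so the sets $\rho^{-1}A'$ exhaust $Q$. The eight quadrants $OO_t(Q)$ add up to $|P_t|+|P_{-t}|$, and the eight quadrants $O(Q)$ add up to $2|\Pi_3|$. This proves (iv).\qed

\section{Proof of Lemma \ref{l:model}}

The statement is invariant under rotations, so we replace $Q$ with the wedge $\{|\arg\zeta|<\pi/4\}$. We prescribe the image of the holomorphic function $g=\de_1u-i\de_2u$ and recover $\zeta$ as a function of $g$.

\medskip

\textsc{Step 1. The hodograph domain.} Let $1<a_+<\sqrt2<a_-$ and $\beta_\pm:=\arccos(1/a_\pm)$, so that $0<\beta_+<\frac\pi4<\beta_-<\frac\pi2$. The points
\[
g_+:=a_+e^{i(3\pi/4+\beta_+)},\qquad g_-:=a_-e^{i(3\pi/4-\beta_-)}
\]
lie on the line $\re(ge^{-3\pi i/4})=1$. Let $\gamma_+$ be the arc of $\{|g|=a_+\}$ from $g_+$ to $\bar g_+$ through $-a_+$. Let $\gamma_-$ be the arc of $\{|g|=a_-\}$ from $g_-$ to $\bar g_-$ through $a_-$. Together with the segments $[g_+,g_-]$ and $[\bar g_+,\bar g_-]$, they bound a convex domain $\cG$ which contains the unit disk. Its angles at $g_\pm$ and $\bar g_\pm$ are $\pi-\beta_\pm$.

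Let $f$ be the conformal map of $\cG$ onto the unit disk with $f(0)=0$ and $f'(0)>0$. It commutes with conjugation and extends to a homeomorphism of the closures. The Schwarz lemma and the distortion theorem for convex maps give $|(f^{-1})'(z)|\geq(1+|z|)^{-2}$, so $|f'|\leq4$. Set $b_\pm:=f(g_\pm)$ and
\[
q:=\frac{(f')^2}{(f-b_+)(f-\bar b_+)(f-b_-)(f-\bar b_-)} .
\]
This function is holomorphic and has no zeros in $\cG$ and, by reflection, across the open sides. It is positive on the real axis. On the boundary, where $f=e^{is}$,
\[
q\,dg^2=-\frac{ds^2}{4(\cos s-\re b_+)(\cos s-\re b_-)} .
\]
Consequently
\begin{equation}\label{e:sign}
q\,dg^2>0\ \text{ along the two segments},\qquad q\,dg^2<0\ \text{ along }\gamma_\pm .
\end{equation}

Let $g_0$ be a vertex, with angle $\pi-\beta$, and put $\alpha:=\pi/(\pi-\beta)\in\,]1,2[$. A M\"obius map $m$ with $m(g_0)=0$ straightens the two sides which meet at $g_0$. By reflection, $f-f(g_0)$ is a holomorphic function of $m^\alpha$ with a simple zero. Hence, as $g\to g_0$,
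\begin{equation}\label{e:corner}
|f'|\leq C|g-g_0|^{\alpha-1},\qquad q=(c+o(1))(g-g_0)^{\alpha-2},\qquad|q'|\leq C|g-g_0|^{\alpha-3},
\end{equation}
with $c\neq0$.

\medskip

\textsc{Step 2. The period condition.} We claim that $a_\pm$ can be chosen so that
\begin{equation}\label{e:period}
J:=\int_{-a_+}^{a_-}g\,q(g)\,dg=0 .
\end{equation}
By Rad\'o's theorem \cite[Theorem 2.11]{Po}, normalized conformal maps of the disk onto Jordan domains converge uniformly whenever parametrizations of the boundaries do. Thus $f^{-1}$ depends continuously on $(a_+,a_-)$, uniformly on the closed disk with respect to the spherical metric. This includes the two limit cases $a_+=\sqrt2$ and $a_-=\infty$, in which $\gamma_+$, respectively $\gamma_-$, reduces to a point. On the real axis $q=(f')^2|f-b_+|^{-2}|f-b_-|^{-2}$. Since $|f'|\leq4$, $J$ is continuous on the open parameter set.

Let $a_+\uparrow\sqrt2$ with $a_-$ fixed. Then $b_+\to-1$, while $b_-$ stays away from the real axis. So the integral over $[0,a_-]$ remains bounded. In the limit $\sqrt q\geq f'/(2(1+f))$, which is not integrable near $g=-\sqrt2$. Hence $q$ is not integrable there either, and Fatou's lemma gives $J\to-\infty$.

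Let $a_-\uparrow\infty$ with $a_+$ fixed. Then $b_-\to1$, while $b_+$ stays away from the real axis. So the integral over $[-a_+,0]$ remains bounded. Near infinity the limit domain is a sector of angle $\pi/2$ with vertex $-\sqrt2$. There $1-f$ is a holomorphic function of $(g+\sqrt2)^{-2}$ with a simple zero, and so $g^2q(g)$ has a positive limit as $g\to+\infty$. Fatou's lemma gives $J\to+\infty$.

The parameter set is connected, so \eqref{e:period} holds for some $(a_+,a_-)$, which we now fix.

\medskip

\textsc{Step 3. Construction of $\Omega$ and $u$.} Define $\zeta(g)$ and $F(g)$ by
\[
d\zeta=-q\,dg,\qquad dF=g\,d\zeta,
\]
with real values at $g=0$ to be chosen below. Both functions commute with conjugation and, by \eqref{e:corner}, are continuous on $\overline\cG$. Let $\Gamma_\pm:=\zeta(\gamma_\pm)$.

Write $g=a_\pm e^{it}$ on $\gamma_\pm$. By \eqref{e:sign}, $d\zeta/dt$ is a positive multiple of $-ie^{-it}=-\sin t-i\cos t$. On $\gamma_-$ we have $|t|<\pi/2$. Hence $\Gamma_-$ is the graph of an even concave function $x_1=k_-(x_2)$. On $\gamma_+$ we have $|t-\pi|<\pi/4$. Hence $\Gamma_+$ is the graph of an even convex function $x_1=k_+(x_2)$ with $|k_+'|<1$. On both arcs $\im g$ and $\im\zeta$ have opposite signs. Since $q>0$ on the real axis,
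\[
\max k_-=\zeta(a_-)<\zeta(-a_+)=\min k_+,
\]
so the two graphs are disjoint.

Along the segment from $g_+$ to $g_-$, $dg$ is a positive multiple of $e^{i\pi/4}$. By \eqref{e:sign}, $d\zeta$ is then a positive multiple of $-e^{-i\pi/4}$. The image is a segment in the lower half plane, and we choose $\zeta(0)$ so that it lies on the ray $\arg\zeta=-\pi/4$. The conjugate segment is mapped into the ray $\arg\zeta=\pi/4$. The concavity of $k_-$ and the bound $|k_+'|<1$ show that $\Gamma_\pm$ lie in the open wedge, except for their endpoints. Thus $\zeta$ maps $\de\cG$ homeomorphically onto a Jordan curve. By the argument principle it maps $\cG$ conformally onto the enclosed domain $\Omega$. By \eqref{e:corner} the angles of $\Omega$ are $(\alpha-1)(\pi-\beta)=\beta$, with $\beta=\beta_\pm$, and so they are acute.

From now on we regard $g$ and $F$ as functions of $\zeta$, and primes denote derivatives in $\zeta$. Let $u:=\re F$, so that $\de_1u-i\de_2u=g$. Then $|\nabla u|=a_\pm$ on $\Gamma_\pm$. As $g\,d\zeta$ is imaginary along $\Gamma_\pm$, $u$ is constant on each arc. The two constants agree by \eqref{e:period}, and we choose the additive constant in $F$ so that they vanish. On the lower straight side $\de_\bn u=\re(ge^{-3\pi i/4})=1$, and the upper one is symmetric. This proves (i).

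We have $\zeta\cdot\nabla u=\re(g\zeta)$ and $|\arg\zeta|\leq\pi/4$. On $\Gamma_+$, $|\arg(-g)|<\pi/4$ and so $\re(g\zeta)<0$. On $\Gamma_-$, $\arg g$ and $\arg\zeta$ have opposite signs and $|\arg g|<\pi/2$, so $\re(g\zeta)>0$. This proves (ii).

Let $r$ be the distance from a corner of $\Omega$ with angle $\beta$. By \eqref{e:corner} it is comparable to $|g-g_0|^{\alpha-1}$. Since $g'=-1/q$ and $1/(\alpha-1)=\pi/\beta-1$, near the corner we obtain
\begin{equation}\label{e:corner2}
C^{-1}r^{\pi/\beta-2}\leq|g'|\leq Cr^{\pi/\beta-2},\qquad|g''|\leq Cr^{\pi/\beta-3},\qquad|(f\circ g)'|\leq Cr^{\pi/\beta-1}.
\end{equation}
The curvature of $\Gamma_\pm$ has modulus $|g'|/a_\pm$, which tends to $0$ at the endpoints. So the arcs are $C^2$ and $\Omega$ is an acute quadrilateral. By \eqref{e:p} we have $(3-\pi/\beta)p<4-p<2$, and therefore $u\in W^{3,p}(\Omega)$.

\medskip

\textsc{Step 4. Nondegeneracy.} Differentiating the conditions in (i) along the boundary gives $\nabla^2u(\bn,\zeta)=0$ on the straight sides and $\nabla^2u\,\omega=-a_\pm\kappa\,\omega$ on $\Gamma_\pm$. Since $\nabla\varphi_0=\nabla^2u\,\zeta$, the function $\varphi_0$ solves \eqref{e:jacobi}.

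Conversely, let $\varphi\in W^{2,p}(\Omega)$ solve \eqref{e:jacobi}. It is smooth up to the open sides, because they and $\kappa$ are smooth. The function
\[
H:=\frac{\de_1\varphi-i\de_2\varphi}{g'}
\]
is then holomorphic in $\Omega$ and smooth up to the open sides. We claim that $H'$ is real on each of them.

Consider a straight side, with unit direction $\tau$. Since $\de_\bn u$ is constant, $g'\tau^2$ is real. Since $\de_\bn\varphi=0$, $(\de_1\varphi-i\de_2\varphi)\tau$ is real. So $H/\tau$ is real, and hence $H'$ is real.

On $\Gamma_\pm$ write $a=a_\pm$ and $\tau:=i\omega$, and denote by a dot the derivative with respect to arc length in the direction $\tau$. As $u$ is harmonic, $\dot\omega=\kappa\tau$ and $\dot\tau=i\kappa\tau$. Differentiating $g=a\bar\omega$ we find $g'=a\kappa\bar\tau^2$. In particular $\kappa\neq0$ on the open arcs. The boundary condition gives $\de_1\varphi-i\de_2\varphi=\bar\tau(\dot\varphi-i\kappa\varphi)$. Therefore
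\[
H=\frac\tau a\Big(\frac{\dot\varphi}\kappa-i\varphi\Big)\qquad\text{and}\qquad H'=\frac{\dot H}\tau=\frac1a\Big(\frac{\ddot\varphi}\kappa-\frac{\dot\kappa\dot\varphi}{\kappa^2}+\kappa\varphi\Big)\in\R ,
\]
which proves the claim.

Now view $H'$ as a function of $z=f(g(\zeta))$ in the unit disk. By Schwarz reflection it extends holomorphically to the Riemann sphere minus the four points $b_\pm,\bar b_\pm$. Since $\nabla\varphi$ is bounded, \eqref{e:corner2} gives near each corner
\[
|H'|\,\Big|\frac{dz}{d\zeta}\Big|\leq C\big(|\nabla^2\varphi|\,r^{2-\pi/\beta}+r^{1-\pi/\beta}\big)r^{\pi/\beta-1}=C\big(r|\nabla^2\varphi|+1\big)\in L^2 .
\]
So the extension is square integrable in $z$ near the four points, which are therefore removable. It follows that $H'$ is a real constant $c$, that is, $H=c\zeta+\zeta_0$. Both $H/\tau$ and $\zeta/\tau$ are real on each straight side. Hence $\zeta_0$ is parallel to both sides, and so $\zeta_0=0$. We conclude that
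\[
\de_1\varphi-i\de_2\varphi=c\,\zeta g'=c\,(\de_1\varphi_0-i\de_2\varphi_0).
\]
Thus $\varphi-c\varphi_0$ is a constant solution of \eqref{e:jacobi}, and it vanishes because $\kappa\neq0$. This proves (iii).\qed

\end{document}
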